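\documentclass[11pt]{amsart}
\usepackage[top=3cm, bottom=3cm, left=2.6cm, right=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\hn}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\gap}{\operatorname{gap}}

\title[Unique extremality and the type problem]{Unique extremality of Teichm\"uller maps and the type problem for Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyperbolic Riemann surface of infinite area. We prove that the geodesic flow on $X$ is ergodic if and only if Teichm\"uller's uniqueness theorem holds for a generic holomorphic quadratic differential whose area on unit balls is bounded. When the flow is not ergodic, the uniquely extremal differentials are nowhere dense. No pants decomposition and no bound on the geometry of $X$ is assumed.

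For a large class of individual differentials, we show that unique extremality is equivalent to the recurrence of an explicit weighted Brownian motion. We also obtain a quantitative form of McMullen's amenability theorem: for any covering of a closed surface, one minus the norm of the Poincar\'e series operator is comparable to the bottom of the spectrum of the cover.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=\D/\Gamma$ be a hyperbolic Riemann surface. A holomorphic quadratic differential $\varphi\neq0$ on $X$ and a number $0<k<1$ determine the {\it Teichm\"uller map} with Beltrami coefficient $k\mu_\varphi$, where $\mu_\varphi=\bar\varphi/|\varphi|$. This map is {\it extremal} if it minimizes the dilatation in its homotopy class relative to the ideal boundary, and {\it uniquely extremal} if it is the only minimizer. Neither property depends on $k$, so we attribute them to $\varphi$. Teichm\"uller's uniqueness theorem, as extended by Strebel, says that $\varphi$ is uniquely extremal when it lies in the space $A(X)$ of finite-area differentials (see \cite{GL}). For differentials of infinite area both properties can fail, and deciding when they hold is a problem that goes back to Strebel \cite{Strebel}.

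\vspace{5pt}
{\em The type problem. } We write $X\in O_G$ when $X$ has no Green's function. Equivalently, the Brownian motion on $X$ is recurrent, or the geodesic flow is ergodic (see \cite{Nicholls}). \v Sari\'c \cite{Saric} characterized this class by the trajectories of finite-area quadratic differentials. Building on that work, Bordenave, Dong and \v Sari\'c \cite{BDS} treated surfaces with an upper-bounded pants decomposition. They proved that such a surface is in $O_G$ exactly when the random walk on the dual graph, with the cuff lengths as conductances, is recurrent.

Our main result is that, on every hyperbolic surface, the type problem and the generic form of Strebel's problem have the same answer. Let $Q(X)$ be the Banach space of holomorphic quadratic differentials on $X$ with
$$
\|\varphi\|_Q=\sup_{x\in X}\int_{B(x,1)}|\varphi|<\infty ,
$$
where $B(x,1)\subset X$ is the hyperbolic ball. It contains $A(X)$ and the Bers space of bounded differentials, and it equals $A(X)$ when $X$ has finite area.

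\begin{thm}\label{thm:main}
Let $X$ be a hyperbolic Riemann surface of infinite area.
\begin{enumerate}[(i)]
\item If $X\in O_G$, then the uniquely extremal differentials contain a dense $G_\delta$ subset of $Q(X)$.
\item If $X\notin O_G$, then the uniquely extremal differentials are nowhere dense in $Q(X)$.
\end{enumerate}
\end{thm}

The surface may have cusps, funnels, arbitrarily short geodesics and arbitrarily large embedded disks. The exceptional set in (ii) is never empty, since it contains $A(X)\setminus\{0\}$. In (i) we make no claim about the exceptional differentials. Together with \cite[Theorems 1.1 and 1.4]{BDS}, the theorem gives criteria in Fenchel--Nielsen coordinates.

\begin{cor}
If an infinite Riemann surface $X$ has an upper-bounded geodesic pants decomposition, then a generic $\varphi\in Q(X)$ is uniquely extremal if and only if the random walk on the dual graph is recurrent. For the Cantor tree surface whose cuffs at level $n$ have length $n^a2^{-n}$, this happens if and only if $a\leq1$.
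\end{cor}

Earlier work on unique extremality is of two kinds. Reich \cite{Reich} and Bo\v zin, Lakic, Markovi\'c and Mateljevi\'c \cite{BLMM} characterized it by the existence of certain approximating sequences in $A(X)$. Such sequences have been constructed in particular cases. For the disk this was done under growth conditions on $\varphi$ (see \cite{Sethares,HR}). Markovi\'c \cite{Markovic} settled a long-standing conjecture by treating $dz^2$ on the plane punctured at the integer lattice, and Luo and Markovi\'c \cite{LM} extended his theorem to quasilattices. These punctured planes are in $O_G$. We know of no earlier result which makes unique extremality equivalent to recurrence.

\vspace{5pt}
{\em Individual differentials and coverings. } The method also gives an exact criterion for a single differential. Lift $\varphi$ to $\D$ and let $m(z)$ be the $|\varphi|$-area of the hyperbolic ball $B(z,1)\subset\D$. We call $\varphi$ {\it doubling}, with constant $D$, if $\int_{B(z,2)}|\varphi|\leq Dm(z)$ for all $z\in\D$. The function $m$ descends to $X$. For compactly supported Lipschitz functions $u$, set
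$$
\En_m(u)=\int_X|\nabla u|^2m\,dA,\qquad \lambda(\varphi)=\inf_u\frac{\En_m(u)}{\int_Xu^2m\,dA},
$$
with the hyperbolic gradient and area. The form $\En_m$ is {\it recurrent} if $\En_m(u_n)\to0$ for some $u_n\to1$ in $L^2_{loc}$. Put
$$
\gap(\varphi)=1-\sup\Big\{\Big|\int_X\mu_\varphi\psi\Big|:\psi\in A(X),\ \int_X|\psi|\leq1\Big\}.
$$
By the Hamilton--Krushkal--Reich--Strebel theorem, $\varphi$ is extremal if and only if $\gap(\varphi)=0$ (see \cite{GL}). We denote by $\lambda_0(X)$ the bottom of the spectrum of the Laplacian, and consider the condition
\begin{enumerate}[(H)]
\item either $\lambda_0(X)>0$, or for some $R\geq1$ every ball of radius $R$ in $\D$ contains a zero of $\varphi$ of odd order at distance at least $1/R$ from all other zeros.
\end{enumerate}
It holds for every $\varphi$ when $X$ is the disk.

\begin{thm}\label{thm:doubling}
Let $\varphi\neq0$ be a doubling differential on a hyperbolic Riemann surface $X$.
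\begin{enumerate}[(i)]
\item If $\varphi$ is uniquely extremal, then $\En_m$ is recurrent. Moreover, $\gap(\varphi)\geq c\lambda(\varphi)$, where $c>0$ depends only on $D$.
\item Assume {\rm (H)}. If $\En_m$ is recurrent, then $\varphi$ is uniquely extremal. Moreover, $\gap(\varphi)\leq C\lambda(\varphi)$, where $C$ depends only on $D$ and the constant in {\rm (H)}.
\end{enumerate}
\end{thm}

Let $\pi:X\to Y$ be a covering of a closed surface, and let $\Theta:A(X)\to A(Y)$ be the push-forward, or Poincar\'e series, operator. McMullen \cite{McMullen} proved that lifts of Teichm\"uller maps stay extremal, and $\|\Theta\|=1$, exactly when the covering is amenable. Effective bounds on $\|\Theta\|$ for certain coverings are given in \cite{BD,CD}. We determine the order of $1-\|\Theta\|$ uniformly over all coverings of $Y$, and we decide when the lift is the only extremal map.

\begin{thm}\label{thm:cover}
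Let $Y$ be a closed Riemann surface of genus at least two, and let $\pi:X\to Y$ be any covering, regular or not.
\begin{enumerate}[(i)]
\item If $\varphi\in A(Y)\setminus\{0\}$ has a zero of odd order, then $\pi^*\varphi$ is uniquely extremal if and only if the Brownian motion on $X$ is recurrent.
\item We have $c\lambda_0(X)\leq1-\|\Theta\|\leq C\lambda_0(X)$, where $c,C>0$ depend only on $Y$.
\end{enumerate}
\end{thm}

We outline the proof of Theorem \ref{thm:main}. As in \cite{BDS}, we replace $X$ by a graph in which crossing a short geodesic has conductance equal to its length. Bang's lemma from the plank problem \cite{Bang} yields an open dense set of differentials whose flat geometry reproduces these conductances. In the transient case, the flat surface then carries a positive supersolution $h$ of a weighted Laplacian. The Riccati transform $\nabla h/h$, suitably scaled and reflected in the horizontal direction, is a vector field along which the Teichm\"uller map can be deformed without increasing its dilatation.

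In the recurrent case, we write $\varphi$ as a sum of integrable pieces and damp the pieces by a function of small energy on the graph. Luo and Markovi\'c \cite{LM} use a meromorphic partition of unity in this way. The new points are that the error is bounded by the Dirichlet energy itself, that a small random perturbation of $\varphi$ neutralizes its zeros, and that a collar costs no more than the length of its core.

\vspace{5pt}
{\em Organization of the paper. } Section \ref{sec:prelim} recalls the infinitesimal theory and defines the graph. The deformation is constructed in Section \ref{sec:flat}, and the open dense set in Section \ref{sec:nondeg}. Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}, and Section \ref{sec:appl} those of Theorems \ref{thm:doubling} and \ref{thm:cover}.

\section{Infinitesimal deformations and the thick-thin graph}
\label{sec:prelim}

We denote the hyperbolic metric by $\rho|dz|$ and its distance by $d$, and we put $\hn\varphi=|\varphi|/\rho^2$. Objects on $X$ are lifted to $\D$ without change of notation, except that $\widetilde T$ is the full preimage of a set $T\subset X$. The mean of a function $u$ over a set $E$ is $u_E$. The constants in $\lesssim$ and $\asymp$ are absolute unless stated otherwise.

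\subsection{Infinitesimally trivial differentials}
Let $N(X)$ be the space of bounded Beltrami differentials $\nu$ such that $\int_X\nu\psi=0$ for all $\psi\in A(X)$. We use the following case of the equivalence theorem of \cite{BLMM}.

\begin{thm}[Bo\v zin, Lakic, Markovi\'c and Mateljevi\'c]\label{thm:BLMM}
The Teichm\"uller map with coefficient $k\mu_\varphi$ is uniquely extremal if and only if $\nu=0$ is the only element of $N(X)$ with $\|\mu_\varphi+\nu\|_\infty\leq1$.
\end{thm}

The next two lemmas are classical. The second is Reich's criterion \cite{Reich}.

\begin{lem}\label{lem:vector}
If a vector field $V$ on $X$ has bounded hyperbolic length and $\bar\partial V$ is bounded, then $\bar\partial V\in N(X)$. Conversely, every $\nu\in N(X)$ equals $\bar\partial V$ for some $V\in W^{1,2}_{loc}$ of hyperbolic length $\lesssim\|\nu\|_\infty$.
\end{lem}

\begin{proof}
For the first claim, integrate $\chi_n\psi\,\bar\partial V$ by parts, where $\chi_n\to1$ are compactly supported and $|\nabla\chi_n|\leq1/n$. For the second, let $V$ be the Cauchy transform of the lift of $\nu$. Pairing $\nu$ with the Poincar\'e series of the Cauchy kernels shows that $V=0$ on $\partial\D$. This boundary condition determines $V$, so $V$ is $\Gamma$-invariant and natural under M\"obius maps. Finally, $|V(0)|\leq2\|\nu\|_\infty$.
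\end{proof}

For $\psi\in A(X)$, put $\mathcal R_\varphi(\psi)=\int_X\big(|\psi|-\re(\mu_\varphi\psi)\big)$.

\begin{lem}\label{lem:reich}
If $\psi_n\in A(X)$, $\psi_n\to\varphi$ pointwise and $\mathcal R_\varphi(\psi_n)\to0$, then $\varphi$ is uniquely extremal.
\end{lem}

\begin{proof}
Let $\nu\in N(X)$ with $|\mu_\varphi+\nu|\leq1$. The non-negative forms $|\psi_n|-\re((\mu_\varphi+\nu)\psi_n)$ have integrals $\mathcal R_\varphi(\psi_n)$. By Fatou's lemma, $\re((\mu_\varphi+\nu)\varphi)=|\varphi|$ almost everywhere, so $\nu=0$.
\end{proof}

\subsection{The graph}
Fix a small absolute constant $\epsilon_0$, and call a simple closed geodesic $\alpha$ {\it short} if its length $\ell_\alpha$ is at most $\epsilon_0$. The standard collars of the short geodesics and the cusp neighborhoods of boundary length $2$ are embedded and pairwise disjoint (see \cite[Chapter 4]{Buser}). Give them conformal coordinates $\zeta=s+it$, $t\in\mathbb R/2\pi\mathbb Z$, in which the collar of $\alpha$ is $\{-10<s<L_\alpha+10\}$ and a cusp neighborhood is $\{s>-10\}$. The {\it thin parts} are the cylinders $C_\alpha=\{0\leq s\leq L_\alpha\}$ and the sets $\{s\geq0\}$ in the cusps. We have $L_\alpha\asymp1/\ell_\alpha$, and in the coordinate $\zeta$
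\begin{equation}\label{eq:rho}
\rho\asymp\frac1{1+\min(s,L_\alpha-s)}\ \text{ on }C_\alpha,\qquad \rho\asymp\frac1{1+s}\ \text{ on a cusp}.
\end{equation}

Let $X_0$ be the closure of the complement of the thin parts. For a component $W$ of $X_0$, let $W^+$ be $W$ together with the adjacent subcylinders of length $10$ of the thin parts. The injectivity radius is bounded below on $W^+$. Fix an absolute $\delta>0$ so small that the balls $B(x,20\delta)$, $x\in X_0$, are embedded, and that any such ball which meets a thin part lies within $s$-distance $1$ of one of its boundary circles.

Let $\V$ be a maximal $\delta$-separated subset of $X_0$. Join two points of $\V$ at distance at most $4\delta$ by an edge of conductance $1$. For each boundary circle of a thin part, choose a vertex within distance $\delta$ of it. Join the two vertices $x_\alpha^-$ and $x_\alpha^+$ chosen for $C_\alpha$ by an edge of conductance $\ell_\alpha$. This defines a connected graph $\G$ of bounded degree. Its Dirichlet form is denoted by $\En_\G$.

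The {\it cell} $T_x$ of $x\in\V$ is its Voronoi cell in $X_0$, together with the cusps and the halves of cylinders $C_\alpha$ for which $x$ was chosen. We regard a function $u=(u_x)$ on $\V$ also as the step function on $X$ equal to $u_x$ on $T_x$.

\begin{lem}\label{lem:graph}
The graph $\G$ is recurrent if and only if $X\in O_G$. Moreover, for finitely supported $u$,
\begin{equation}\label{eq:nonlocal}
\int_X\int_\D(u(z)-u(w))^2e^{-\frac75d(z,w)}\,dA(w)\,dA(z)\lesssim\En_\G(u).
\end{equation}
\end{lem}

\begin{proof}
We adapt Kanai's discretization \cite{Kanai}. Interpolate $u$ on $X_0$ by a uniformly Lipschitz partition of unity subordinate to the balls $B(x,2\delta)$. At each end of a thin part, pass within a unit subcylinder to the value at the chosen vertex. Keep this value in a cusp, and interpolate linearly in $s$ across a collar. By \eqref{eq:rho} and $L_\alpha\asymp1/\ell_\alpha$, the resulting function $\hat u$ satisfies
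$$
\int_X\big(|\nabla\hat u|^2+(\hat u-u)^2\big)\,dA\lesssim\En_\G(u).
$$
It can be cut off in the cusps with arbitrarily little energy. Conversely, given $f\in C_c^\infty(X)$, put $u_x=f_{B(x,\delta)}$. The Poincar\'e inequality and the Cauchy--Schwarz inequality in $s$ give $\En_\G(u)\lesssim\int|\nabla f|^2dA$. Both recurrence properties mean that $1$ is a limit of compactly supported functions with energy tending to zero (see \cite[Chapter 2]{LP}), so they are equivalent.

For \eqref{eq:nonlocal}, the contribution of $u-\hat u$ is $\lesssim\int(u-\hat u)^2dA$. For $\hat u$, use polar coordinates about $z$, the Cauchy--Schwarz inequality along geodesics and the invariance of the Liouville measure. This bounds its contribution by $2\pi\int_0^\infty\tau^2e^{-7\tau/5}\sinh\tau\,d\tau\cdot\int_X|\nabla\hat u|^2dA$.
\end{proof}

\section{From transience to non-uniqueness}
\label{sec:flat}

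Let $\varphi\neq0$ be any holomorphic quadratic differential, and let $X_\varphi$ be the complement of its zeros, with the flat metric $|\varphi|$. Let $r(p)$ be the infimum of the flat lengths of paths from $p$ that leave every compact subset of $X_\varphi$. The flat disk of radius $r(p)$ about $p$ is immersed in $X$. By the Schwarz lemma, $r\leq2/\rho$ in a natural parameter of $\varphi$. The function $r$ is $1$-Lipschitz for the flat metric. For $u\in C_c^\infty(X_\varphi)$, define
$$
\En_\varphi(u)=\int_{X_\varphi}r^2|\nabla u|^2\,dx\,dy ,
$$
where $|\nabla u|^2dx\,dy$ may be computed in any conformal coordinate. We write $\En_\varphi(u;\Omega)$ for the integral over $\Omega$.

\begin{prop}\label{prop:riccati}
Suppose that $0\leq\theta\leq1$ is measurable and $\int\theta u^2|\varphi|\leq\En_\varphi(u)$ for all $u\in C_c^\infty(X_\varphi)$. Then some $\nu\in N(X)$ satisfies $|\mu_\varphi+\nu|\leq1-c\theta$, where $c>0$ is absolute. In particular, if $\theta>0$ on a set of positive measure, then $\varphi$ is not uniquely extremal.
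\end{prop}

\begin{proof}
We work in natural parameters $w=x+iy$, in which $\varphi=dw^2$ and $\mu_\varphi=1$. On each relatively compact smooth domain the form $\En_\varphi(u)-\frac12\int\theta u^2|\varphi|$ is coercive. Hence
$$
\operatorname{div}(r^2\nabla h)+\tfrac12\theta h=0
$$
has a positive solution there with boundary values $1$. Exhausting $X_\varphi$, normalizing at a point and using Harnack's inequality, we get a positive solution $h$ on $X_\varphi$.

Rescale the flat disk of radius $r(p)/2$ about $p$ to unit size. The equation becomes $\Delta h+b_1\cdot\nabla h+b_0h=0$, with $b_0$ and $b_1$ bounded by absolute constants. Harnack's inequality and the interior $W^{2,q}$ estimates \cite[Chapters 8 and 9]{GT} give $r|\nabla h|\lesssim h$. Put
$$
F=(F_1,F_2)=r^2\frac{\nabla h}h,\qquad G=\frac{|F|}r\lesssim1 .
$$
Since $\nabla h/h$ is a gradient and $|\nabla r|\leq1$, we have
$$
\operatorname{div}F=-\tfrac12\theta-G^2,\qquad|\operatorname{curl}F|\leq2G .
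$$
The vector field $V=(F_1-iF_2)\,\partial/\partial w$ is unchanged by $w\mapsto\pm w+const$, so it is globally defined. Its derivative $\nu_0=\bar\partial V$ satisfies
$$
\re\nu_0=-\tfrac14\theta-\tfrac12G^2,\qquad|\operatorname{Im}\nu_0|\leq G .
$$
Thus $|\nu_0|^2\lesssim-\re\nu_0$. For a small absolute $\tau>0$ we obtain $|1+\tau\nu_0|^2\leq1+\tau\re\nu_0\leq1-\tau\theta/4$.

The hyperbolic length of $V$ is $\rho rG\lesssim1$. In particular $V$ is bounded near the zeros of $\varphi$, so $\bar\partial V=\nu_0$ holds as distributions on all of $X$. By Lemma \ref{lem:vector}, $\nu=\tau\nu_0\in N(X)$. The last claim follows from Theorem \ref{thm:BLMM}.
\end{proof}

The hypothesis of the proposition will be checked with the following local estimate.

\begin{lem}\label{lem:local}
Let $\Omega$ be a disk or a finite cylinder, with coordinate $\zeta$, that is conformally immersed in $X$, and let $K\subset\Omega$ be compact. Suppose that $\varphi=f\,d\zeta^2$ with $\sup_\Omega|f|\leq Bm$ and $\sup_K|f|\geq m/B$ for some $m,B>0$. With constants depending only on $\Omega$, $K$, $B$ and $\eta$, the following holds.
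\begin{enumerate}[(a)]
\item For some $0<c\leq1$, we have $\int_K(m/|f|)^c\lesssim1$.
\item For $\eta>0$ and $E=K\cap\{|f|\geq\eta m\}$, we have $m\int_E(u-u_E)^2\lesssim\En_\varphi(u;\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $f/m$ lie in a compact family that does not contain $0$. By Hurwitz's theorem, they have a bounded number of zeros $\zeta_i$ near $K$, and $|f|\gtrsim m\prod_i\operatorname{dist}(\cdot,\zeta_i)$ on $K$. This gives (a).

It suffices to prove (b) along a sequence with $f_n/m_n\to f$. Choose a connected smooth domain $\Omega'\Subset\Omega\setminus\{f=0\}$ that contains $K\cap\{|f|\geq\eta/2\}$. For large $n$ we have $E\subset\Omega'$, and $|f_n|\gtrsim m_n$ on a fixed neighborhood of $\overline{\Omega'}$. Hence $r^2\gtrsim m_n$ on $\Omega'$, and we apply the Poincar\'e inequality on $\Omega'$.
\end{proof}

By (a), $E$ misses an arbitrarily small part of $K$ when $\eta$ is small. By (b), subsets $E',E''\subset E$ of area $\gtrsim1$ satisfy $m(u_{E'}-u_{E''})^2\lesssim\En_\varphi(u;\Omega)$.

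\section{Nondegenerate quadratic differentials}
\label{sec:nondeg}

In this section and the next, $X$ has infinite area. On a collar or a cusp we write $\varphi=f\,d\zeta^2$ and $f=\sum a_ke^{k\zeta}=f_-+a_0+f_+$, where $f_-$ and $f_+$ collect the terms with $k<0$ and $k>0$. On the collar of $\alpha$, the mean $a_0$ is denoted by $a_\alpha(\varphi)$.

\begin{lem}\label{lem:Q}
Let $\|\varphi\|_Q\leq1$. Then $\hn\varphi\lesssim1$ on every $W^+$. On $C_\alpha$ we have $|a_\alpha(\varphi)|\lesssim\ell_\alpha$, $|f_-|\lesssim e^{-s}$ and $|f_+|\lesssim e^{s-L_\alpha}$. On a cusp, $f=f_-$ and $|f|\lesssim e^{-s}$.
\end{lem}

\begin{proof}
The first bound is the mean value inequality. With Cauchy's estimates, it gives the bounds on $f_\pm$. A unit ball centered on $\alpha$ contains a subcylinder of length $\gtrsim1/\ell_\alpha$, which bounds $a_\alpha$. In a cusp, the subcylinder $[s,3s/2]$ lies in a unit ball for large $s$, so $a_k=0$ for $k\geq0$.
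\end{proof}

\subsection{Poincar\'e series}
Let $j$ range over the vertices and the short geodesics. Put $T_\alpha=C_\alpha$, and $\ell_x=1$ for $x\in\V$. Define
$$
k_j(z)=\ell_j\int_{\widetilde T_j}e^{-2d(z,w)}\,dA(w),\qquad k'_j(z)=\ell_j\int_{\widetilde T_j}e^{-\frac75d(z,w)}\,dA(w).
$$
The sets $T_j$ overlap with multiplicity at most two, and $\widetilde T_j$ has area $\gtrsim1$ within distance $1$ of each of its points. Since $e^{-\kappa d(z,\cdot)}$ is integrable on $\D$ for $\kappa>1$, we get
\begin{equation}\label{eq:k}
k_j\leq k_j',\qquad\sum_jk_j'\lesssim1,\qquad\sum_j\Big(\frac{k_j}{k_j'}\Big)^2\leq\sum_je^{-\frac65d(z,T_j)}\lesssim1 .
\end{equation}

The form $d\zeta^2$ on the collar of $\alpha$ extends to the annular cover, so it defines one differential on $\D$ for each lift of $\alpha$. Let $q_\alpha\in A(X)$ be $\ell_\alpha$ times the sum of these differentials. At distance $\tau$ from a lift of $\alpha$, the corresponding term has $\hn{d\zeta^2}=(2\pi/\ell_\alpha)^2\cosh^{-2}\tau$. Outside the corresponding lift $C$ of $C_\alpha$, this is $\lesssim e^{-2d(z,C)}\lesssim\int_Ce^{-2d(z,w)}dA(w)$. Therefore
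\begin{equation}\label{eq:qalpha}
\hn{q_\alpha-\ell_\alpha1_{C_\alpha}d\zeta^2}\lesssim k_\alpha\lesssim\ell_\alpha .
\end{equation}
It follows that $|q_\alpha|\lesssim\ell_\alpha|d\zeta|^2$ on $C_\alpha$. Evaluating on the core gives $a_\alpha(q_\alpha)=\ell_\alpha(1+O(\ell_\alpha^2))$, with a constant independent of $\epsilon_0$. We choose $\epsilon_0$ so that $|a_\alpha(q_\alpha)|\geq\ell_\alpha/2$.

The Bergman projection
$$
P\psi(z)=\frac3\pi\int_\D\frac{(1-|w|^2)^2\psi(w)}{(1-z\bar w)^4}\,|dw|^2
$$
commutes with $\Gamma$, fixes bounded holomorphic differentials, and satisfies $\hn{P\psi}(z)\lesssim\int_\D\hn\psi e^{-2d(z,\cdot)}dA$ (see \cite[Chapter III]{Kra}). For $y\in X$, let $\Lambda_y(\varphi)$ be the value of $\varphi$ at $y$ in a fixed unit frame. Let $q_y$ represent $\Lambda_y$ for the inner product $(\psi_1,\psi_2)=\int_X\psi_1\bar\psi_2\rho^{-2}$. It is the Poincar\'e series of the reproducing kernel of $\D$, so $\hn{q_y}(z)\lesssim\sum_{\gamma\in\Gamma}e^{-2d(z,\gamma y)}$.

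\begin{lem}\label{lem:large}
There are absolute constants $N_0$ and $c>0$ such that, if $x\in\V$ lies in a component of $X_0$ with more than $N_0$ vertices, then $\Lambda_y(q_y)\geq c$ for some $y=y_x\in B(x,\delta)$.
\end{lem}

\begin{proof}
Otherwise there are pointed surfaces $(X_n,x_n)$ whose components have more than $n$ vertices, and on which $\sup_{B(x_n,\delta)}\Lambda_y(q_y)\to0$. The injectivity radius at $x_n$ is bounded below, so we may pass to a geometric limit $(X_\infty,x_\infty)$. For each $N$, the limit contains $N$ disjoint embedded balls of radius $\delta/2$, so it has infinite area. The Poincar\'e series for $\Lambda_y(q_y)$ have uniformly small tails, and therefore converge to the corresponding series of $X_\infty$. Hence every square-integrable holomorphic quadratic differential on $X_\infty$ vanishes near $x_\infty$. This is impossible, because a surface of infinite area carries a non-zero one, for instance the Poincar\'e series of a suitable polynomial (see \cite[Chapter III]{Kra}).
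\end{proof}

We call a component of $X_0$ {\it large} if it has more than $N_0$ vertices, and {\it small} otherwise. Since $X$ has infinite area, every small component is adjacent to a collar. Put $\Lambda_\alpha(\varphi)=a_\alpha(\varphi)/\ell_\alpha$. Let $\mathcal I$ consist of the short geodesics and of the points $y_x$ for $x$ in large components.

\begin{definition}
A differential $\varphi\in Q(X)$ is nondegenerate if $\inf_{i\in\mathcal I}|\Lambda_i(\varphi)|>0$.
\end{definition}

\begin{prop}\label{prop:dense}
The nondegenerate differentials form an open dense subset of $Q(X)$.
\end{prop}

\begin{proof}
The functionals $\Lambda_i$ are uniformly bounded by Lemma \ref{lem:Q}, so the set is open. By \eqref{eq:k}, \eqref{eq:qalpha} and the bound on $q_y$, the form $\sum_{i\in\mathcal I}|q_i|$ has mass $\lesssim1$ on every unit ball. Unfolding to the annular cover shows that $(\psi,q_\alpha)$ is a positive multiple of $\Lambda_\alpha(\psi)$ for bounded $\psi$. Thus $(q_j,q_i)=c_i\Lambda_i(q_j)$ with $c_i>0$, and $\Lambda_i(q_i)\gtrsim1$ for all $i\in\mathcal I$.

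We now use Bang's argument \cite{Bang}. Given $\varphi$, $\epsilon>0$ and a finite subset of $\mathcal I$, choose unimodular numbers $\omega_i$, indexed by this subset, which maximize
$$
2\re\sum_i\bar\omega_ic_i\Lambda_i(\varphi)+\epsilon\Big(\sum_i\omega_iq_i,\sum_i\omega_iq_i\Big).
$$
Put $\varphi'=\varphi+\epsilon\sum\omega_iq_i$. Maximality in the single variable $\omega_i$ says that $\bar\omega_i\Lambda_i(\varphi'-\epsilon\omega_iq_i)\geq0$. Hence $|\Lambda_i(\varphi')|\geq\epsilon\Lambda_i(q_i)\gtrsim\epsilon$. Exhaust $\mathcal I$ and pass to a subsequence along which every $\omega_i$ converges. The locally uniform limit of the $\varphi'$ is nondegenerate and lies at distance $\lesssim\epsilon$ from $\varphi$.
\end{proof}

\subsection{Growth estimates}
In the next two lemmas $\varphi$ is nondegenerate. The constants depend only on an upper bound for $\|\varphi\|_Q$ and a lower bound for $\inf|\Lambda_i(\varphi)|$.

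\begin{lem}\label{lem:thick}
For each component $W$ of $X_0$ there is $m_W>0$ such that $\hn\varphi\lesssim m_W$ on $W^+$ and $\sup_{B(x,\delta)}\hn\varphi\gtrsim m_W$ for all $x\in\V\cap W$. Moreover, $m_W=1$ if $W$ is large, and $m_W\gtrsim\ell_\alpha$ for every collar adjacent to $W$.
\end{lem}

\begin{proof}
For large $W$ this follows from Lemma \ref{lem:Q} and the definition. For small $W$, put $m_W=\sup_W\hn\varphi$. Suppose that $C_\alpha$ is attached to $W$ along $s=0$. Then $m_W\gtrsim|a_\alpha|\gtrsim\ell_\alpha$, and $|f_+|\lesssim e^{-L_\alpha}\lesssim m_W$ for $0\leq s\leq10$. Therefore $|f_-|\lesssim m_W$ on $s=0$, and on $s\geq0$ by the maximum principle. The same argument applies in cusps. This proves the upper bound on $W^+$.

The lower bound holds at one vertex of $W$. By Lemma \ref{lem:local}(a) on $B(x,20\delta)$, it passes from a vertex $x$ to its neighbors in $W$, and at most $N_0$ steps are needed.
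\end{proof}

\begin{lem}\label{lem:collar}
On the collar of $\alpha$, put $L=L_\alpha$, $a=a_\alpha(\varphi)$ and $M(s)=\max_t|f(s+it)|$. The function $\log M$ is Lipschitz on $[-8,L+8]$ with constant $\lesssim1$. There is a closed interval $I\subset[2,L-2]$, possibly empty, such that $|f-a|\leq|a|/4$ whenever $\operatorname{dist}(s,I)\leq2$, and
\begin{equation}\label{eq:geometric}
\sum_{n\in\mathbb Z\cap[0,L],\ n\notin I}\Big(\frac{|a|}{M(n)}\Big)^c\lesssim_c1\qquad\text{for every }c>0 .
\end{equation}
\end{lem}

\begin{proof}
The function $\log M$ is convex. By Lemma \ref{lem:thick}, $M\lesssim m_W$ on $(-10,10)$ and $M\gtrsim m_W$ at some point of $[-1,1]$. So the slope of $\log M$ is bounded on $[-8,8]$. The same holds near $L$, and the slope is monotone.

Let $\beta(s)=\max_{k\neq0}|a_k|e^{ks}\leq M(s)$. Then $|f-a|\leq(\beta(s-1)+\beta(s+1))/(e-1)$. The function $\log\beta$ is convex with non-zero integer slopes. Let $I$ be the set of $s\in[2,L-2]$ with $\beta(s-3)\leq|a|/5$ and $\beta(s+3)\leq|a|/5$. It is an interval, and the bound on $f-a$ follows. If $n\in[2,L-2]\setminus I$, then $M(n)\gtrsim\beta(n\pm3)>|a|/5$ for one choice of sign. The set $\{\beta>|a|/5\}$ is a union of at most two intervals along which $\beta$ grows at least exponentially with rate one. So the sum is bounded by geometric series, together with boundedly many terms that are at most $1$.
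\end{proof}

In particular, Lemma \ref{lem:local} applies with $\Omega=\{|s-n|<4\}$, $K=\{|s-n|\leq3\}$ and $m=M(n)$, for every $n\in[0,L]$.

\section{Random walks and unique extremality}
\label{sec:main}

We now prove Theorem \ref{thm:main}. Throughout this section the constants may depend on the nondegenerate differential $\varphi$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By Proposition \ref{prop:dense}, it suffices to show that a nondegenerate $\varphi$ is not uniquely extremal. By Lemma \ref{lem:local}(a), we can fix $0<\eta\leq1/2$ such that all the sets
$$
E_x=B(x,\delta)\cap\{\hn\varphi\geq\eta m_W\},\qquad E_n=\{|s-n|\leq1,\ |f|\geq\eta M(n)\}
$$
have area $\gtrsim1$. Here $x\in\V\cap W$, and $n\in[0,L_\alpha]$ is an integer level in a collar. Given $u\in C_c^\infty(X_\varphi)$, put $u_x=u_{E_x}$. For vertices $x,y\in W$ at distance at most $4\delta$, Lemma \ref{lem:local}(b) gives
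\begin{equation}\label{eq:edge}
m_W(u_x-u_y)^2\lesssim\En_\varphi(u;B(x,20\delta)).
\end{equation}

In the collar of $\alpha$, the same lemma gives
$$
(u_{E_n}-u_{E_{n+1}})^2\lesssim R_n\,\En_\varphi(u;\{|s-n|<4\})
$$
with $R_n=1/M(n)$. If $n$ and $n+1$ lie in $I$, we can do better. The sets $E_n$ and $E_{n+1}$ are then full cylinders. Since $|f|\geq3|a|/4$ on the $2$-neighborhood of $I$, we have $r^2\gtrsim|a|(1+\operatorname{dist}(n,\partial I))^2$ on these cylinders. So we may take $R_n=|a|^{-1}(1+\operatorname{dist}(n,\partial I))^{-2}$. With \eqref{eq:geometric}, this gives $\sum_nR_n\lesssim1/|a|\lesssim1/\ell_\alpha$. Lemma \ref{lem:local}(b) also compares $E_{x_\alpha^\pm}$ with the first and last $E_n$, with a factor $\lesssim1/|a|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cuff}
\ell_\alpha(u_{x_\alpha^+}-u_{x_\alpha^-})^2\lesssim\En_\varphi(u;\{-10<s<L_\alpha+10\}).
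\end{equation}

On each small component, replace $(u_x)$ by its value at one fixed vertex, and call the resulting finitely supported function $u'$. By \eqref{eq:edge} and $m_W\gtrsim\ell_\alpha$, the inequality \eqref{eq:cuff} persists for $u'$ once we add the energy of $u$ on $W^+$ for the adjacent small components $W$. All these regions have bounded overlap, and $m_W=1$ on large components. Therefore $\En_\G(u')\lesssim\En_\varphi(u)$.

By Lemma \ref{lem:graph}, $\G$ is transient. Fix a vertex $x$ at which $u'_x=u_x$ by construction. Transience gives $u_x^2\lesssim\En_\G(u')\lesssim\En_\varphi(u)$, and then Lemma \ref{lem:local}(b) gives $\int_{E_x}u^2|\varphi|\lesssim\En_\varphi(u)$. Proposition \ref{prop:riccati} applies with $\theta$ a small multiple of $1_{E_x}$.
\end{proof}

For the other direction we need an elementary inequality. Given $\Phi\neq0$, the function $\varrho(\psi)=|\psi|-\re(\psi\bar\Phi/|\Phi|)$ on $\mathbb C$ is subadditive and at most $2|\psi|$. For real $u$, we have $u^2\Phi+2uv_1=\Phi(u+v_1/\Phi)^2-v_1^2/\Phi$, and $\varrho(\Phi b^2)=2|\Phi|(\operatorname{Im}b)^2$ for $b\in\mathbb C$. Hence
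\begin{equation}\label{eq:square}
\varrho(u^2\Phi+2uv_1+v_2)\leq4\frac{|v_1|^2}{|\Phi|}+2|v_2| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Fix a nondegenerate $\varphi$. We will find arbitrarily small perturbations of $\varphi$ that satisfy the hypothesis of Lemma \ref{lem:reich}.

\smallskip
{\it Step 1: the random differential.} Put $\varphi_\alpha=\Lambda_\alpha(\varphi)q_\alpha$ and $\varphi'=\varphi-\sum_\alpha\varphi_\alpha$. By Lemma \ref{lem:Q}, \eqref{eq:rho} and \eqref{eq:qalpha}, $\hn{\varphi'}$ is bounded. For $x\in\V$, put $\varphi_x=P(1_{T_x}\varphi')$. Then $\varphi=\sum_j\varphi_j$, every $\varphi_j$ lies in $A(X)$, and
\begin{equation}\label{eq:pieces}
\hn{\varphi_j}(z)\lesssim k_j(z)\qquad\text{unless $j=\alpha$ and $z\in C_\alpha$}.
\end{equation}
In the excluded case, $|\varphi_\alpha|\lesssim\ell_\alpha|d\zeta|^2$. In particular, $\sum|\varphi_j|$ has bounded mass on unit balls.

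Let $\xi_j$ be independent and uniformly distributed in the unit disk. Put
$$
\Phi_j=(1+\epsilon\xi_j)\varphi_j,\qquad\Phi=\sum_j\Phi_j .
$$
For every value of $(\xi_j)$ we have $\|\Phi-\varphi\|_Q\lesssim\epsilon$. So for small $\epsilon$ all these differentials are nondegenerate, with uniform constants. From now on the constants may depend on $\epsilon$ as well, except where we require $\epsilon$ to be small.

Let $\sigma=(\sum_j\hn{\varphi_j}^2)^{1/2}$. In a unit frame at $z$, the variable $\sum\xi_j\varphi_j(z)$ has a rotation-invariant log-concave law with variance $\sigma(z)^2/2$. The density of such a law is $\lesssim\sigma(z)^{-2}$. Therefore
\begin{equation}\label{eq:smallball}
\mathbb E\big[1/\hn\Phi(z)\big]\lesssim1/\sigma(z).
\end{equation}

\smallskip
{\it Step 2: damping the pieces.} Let $u\geq0$ be finitely supported on $\V$. Put
$$
u_\alpha=\min(u_{x_\alpha^-},u_{x_\alpha^+}),\qquad\Delta_\alpha=|u_{x_\alpha^+}-u_{x_\alpha^-}|,\qquad\psi=\sum_ju_j^2\Phi_j\in A(X).
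$$
We claim that
\begin{equation}\label{eq:claim}
\mathbb E\,\mathcal R_\Phi(\psi)\lesssim\En_\G(u).
\end{equation}
For $p=1,2$, define $v_p(z)=\sum_j(u_j-u(z))^p\Phi_j(z)$, where the term $j=\alpha$ is omitted if $z\in C_\alpha$. Also put $J(z)=\sum_j(u_j-u(z))^2k_j'(z)$. For $w\in\widetilde C_\alpha$ we have
$$
\ell_\alpha(u_\alpha-u(z))^2\leq2\ell_\alpha\Delta_\alpha^2+2(u(w)-u(z))^2 ,
$$
and $C_\alpha$ has bounded area. So \eqref{eq:nonlocal} gives $\int_XJ\,dA\lesssim\En_\G(u)$.

By \eqref{eq:pieces} and \eqref{eq:k}, we have $\hn{v_2}\lesssim J$ and $\hn{v_1}^2\lesssim J$. Summing over the same indices as in $v_1$, two applications of the Cauchy--Schwarz inequality also give
$$
\hn{v_1}^2\lesssim J\sum_j\frac{\hn{\varphi_j}^2}{k_j'}\lesssim J\sigma\Big(\sum_j\Big(\frac{k_j}{k_j'}\Big)^2\Big)^{1/2}\lesssim J\sigma .
$$
These bounds are deterministic. With \eqref{eq:smallball}, they show that the area form
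$$
\Xi=\frac{|v_1|^2}{|\Phi|}+|v_2|+J\,dA
$$
satisfies $\mathbb E\int_X\Xi\lesssim\En_\G(u)$. Outside the cylinders $C_\alpha$ we have $\psi=u^2\Phi+2uv_1+v_2$, so $\varrho(\psi)\lesssim\Xi$ by \eqref{eq:square}. To prove \eqref{eq:claim}, it remains to show for each $\alpha$ that
\begin{equation}\label{eq:collarclaim}
\mathbb E\int_{C_\alpha}\varrho(\psi)\lesssim\mathbb E\int_{C_\alpha}\Xi+\ell_\alpha\Delta_\alpha^2 .
\end{equation}

\smallskip
{\it Step 3: the outer part of a collar.} Write $\ell=\ell_\alpha$ and $\Delta=\Delta_\alpha$, and identify differentials on $C_\alpha$ with their coefficients in $\zeta$. Apply Lemma \ref{lem:collar} to $\Phi^0=\Phi-\epsilon\xi_\alpha\varphi_\alpha$, whose mean has size $\asymp\ell$. This gives an interval $I$ that does not depend on $\xi_\alpha$. Let $C'=\{s\in I\}$.

Since $0\leq u_\alpha\leq u(z)$ on $C_\alpha$, we can write $u^2-u_\alpha^2=2ub$ with $0\leq b\leq\Delta$. Then $\psi=u^2\Phi+2u(v_1-b\Phi_\alpha)+v_2$, and \eqref{eq:square} gives
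$$
\varrho(\psi)\lesssim\Xi+\Delta^2\frac{|\varphi_\alpha|^2}{|\Phi|}.
$$
Averaging over $\xi_\alpha$ alone, and using $|\varphi_\alpha|\lesssim\ell$, we get
$$
\mathbb E_{\xi_\alpha}\frac{|\varphi_\alpha|^2}{|\Phi|}\lesssim\frac{|\varphi_\alpha|^2}{\max(|\Phi^0|,\epsilon|\varphi_\alpha|)}\lesssim\ell\min\Big(1,\frac\ell{|\Phi^0|}\Big)\leq\ell\Big(\frac\ell{|\Phi^0|}\Big)^c ,
$$
where $c$ comes from Lemma \ref{lem:local}(a). The set $C_\alpha\setminus C'$ is covered by the bands $|s-n|\leq1$ with $n\notin I$. By Lemma \ref{lem:local}(a) and \eqref{eq:geometric}, the right-hand side has integral $\lesssim\ell$ over these bands. This proves the bound \eqref{eq:collarclaim} for the integral over $C_\alpha\setminus C'$.

\smallskip
{\it Step 4: the inner part of a collar.} Suppose that $I\neq\emptyset$, and let $C''=\{\operatorname{dist}(s,I)\leq1\}$. For small $\epsilon$, Lemma \ref{lem:collar} gives $|\Phi|\asymp\ell$ on $C''$. We now expand around $u_\alpha$. The functions
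$$
h_p=\sum_{j\neq\alpha}(u_j-u_\alpha)^p\Phi_j,\qquad p=1,2,
$$
are holomorphic on all of $C_\alpha$, and $\psi=u_\alpha^2\Phi+2u_\alpha h_1+h_2$. By \eqref{eq:square},
$$
\varrho(\psi)\lesssim|h_1|^2/\ell+|h_2|\qquad\text{on }C'.
$$
Let $C^*$ be the middle third of $C_\alpha$. For holomorphic $h$ and $p=1,2$ we have
\begin{equation}\label{eq:modes}
\int_{C'}|h|^p\lesssim\int_{C''\setminus C'}|h|^p+\int_{C^*}|h|^p .
\end{equation}
Indeed, the non-constant Fourier modes of $h$ decay exponentially from the two ends of $C'$ and are controlled by the first integral. The constant mode is controlled by the second.

With $g=\Phi-\Phi_\alpha$ and $\tau=u(z)-u_\alpha\in[0,\Delta]$, we have
$$
h_1=v_1+\tau g,\qquad h_2=v_2+2\tau v_1+\tau^2g .
$$
On $C''\setminus C'$, which has Euclidean area at most $4\pi$, we have $|g|\lesssim\ell\asymp|\Phi|$. Hence $|h_1|^2/\ell+|h_2|\lesssim\Xi+\ell\Delta^2$ there. On $C^*$ we have $\rho\asymp\ell$, and $\hn g\lesssim1$ by \eqref{eq:pieces}. Hence
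$$
|h_1|^2/\ell+|h_2|\lesssim\big(\hn{h_1}^2+\hn{h_2}\big)\rho^2\lesssim(J+\Delta^2)\rho^2\qquad\text{on }C^*,
$$
and $C^*$ has hyperbolic area $\asymp\ell$. By \eqref{eq:modes}, $\int_{C'}\varrho(\psi)\lesssim\int_{C_\alpha}\Xi+\ell\Delta^2$. This completes the proof of \eqref{eq:collarclaim} and of \eqref{eq:claim}.

\smallskip
{\it Step 5: conclusion.} By Lemma \ref{lem:graph}, there are finitely supported $0\leq u^{(n)}\leq1$ with $u^{(n)}\to1$ pointwise and $\En_\G(u^{(n)})\leq2^{-n}$. The corresponding $\psi_n$ converge to $\Phi$ locally uniformly. By \eqref{eq:claim}, $\mathcal R_\Phi(\psi_n)\to0$ almost surely.

Let $(K_n)$ be a compact exhaustion of $X$. Let $O_n$ be the set of $\phi\in Q(X)\setminus\{0\}$ for which some $\psi\in A(X)$ has $\mathcal R_\phi(\psi)<1/n$ and $\sup_{K_n}\hn{\psi-\phi}<1/n$. It is open, by dominated convergence. The elements of $\bigcap O_n$ are uniquely extremal by Lemma \ref{lem:reich}. This intersection contains almost every $\Phi$, for all nondegenerate $\varphi$ and all small $\epsilon$. By Proposition \ref{prop:dense}, it is dense.
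\end{proof}

\section{Applications to doubling differentials and coverings}
\label{sec:appl}

Let $\varphi$ be doubling. In this section all balls lie in $\D$, and the constants may depend on $D$. The function $m$ is comparable at points a bounded distance apart, and $\sup_{B(z,1)}\hn\varphi\asymp m(z)$. So Lemma \ref{lem:local} applies on $\Omega=B(z,4)$ with the constant $m(z)$. Testing with a bump function on a unit ball of $X$ shows that $\lambda(\varphi)\lesssim1$. We will repeatedly use the identity $\int_X\int_{B(z,R)}F\,dA\,dA(z)=\operatorname{area}(B(0,R))\int_XF\,dA$ for functions $F\geq0$ on $X$.

\begin{proof}[Proof of Theorem \ref{thm:doubling}(i)]
By Lemma \ref{lem:local}(a), we can choose $\eta$ such that $E=\{\hn\varphi\geq\eta m\}$ misses as small a fraction of every unit ball as we please. By the mean value inequality, we may arrange that
\begin{equation}\label{eq:sampling}
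\int_E|\psi|\geq\frac12\int_X|\psi|\qquad\text{for all }\psi\in A(X).
\end{equation}
For $u\in C_c^\infty(X_\varphi)$, let $\hat u(z)$ be the mean of $u$ over $\widetilde E$ with the weight $(1-d(z,\cdot))_+$. It is a compactly supported Lipschitz function on $X$. Lemma \ref{lem:local}(b) gives
$$
m(z)\Big(|\nabla\hat u(z)|^2+\int_{\widetilde E\cap B(z,1)}(u-\hat u(z))^2dA\Big)\lesssim\En_\varphi(u;B(z,4)).
$$

Suppose that $0\leq\theta_0\lesssim1$ and that $\int\theta_0f^2m\,dA\leq\En_m(f)$ for all test functions $f$. Take $f=\hat u$ and integrate the last inequality over $X$. Using $\hn\varphi\lesssim m$, we get
$$
\int\theta u^2|\varphi|\leq\En_\varphi(u),\qquad\theta(z)=c\,1_E(z)\int_{B(z,1)}\theta_0\,dA,
$$
for a small $c>0$. If $\En_m$ is not recurrent, then by the Poincar\'e inequality we can take for $\theta_0$ a small multiple of the indicator function of a ball. Proposition \ref{prop:riccati} then shows that $\varphi$ is not uniquely extremal.

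We can always take $\theta_0=\lambda(\varphi)$. We then obtain $\nu\in N(X)$ with $|\mu_\varphi+\nu|\leq1-c'\lambda(\varphi)1_E$. Together with \eqref{eq:sampling}, this gives $\gap(\varphi)\geq c'\lambda(\varphi)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}(ii)]
For a vector field $U$, put $\|U\|^2=\int_X\rho^2|U|^2|\varphi|$. We first show that (H) implies
\begin{equation}\label{eq:hardy}
\|U\|^2\lesssim\int_X|\bar\partial U|^2|\varphi|
\end{equation}
for compactly supported $U\in W^{1,2}$. We may assume that $U$ is smooth. In natural parameters $U=g\,\partial/\partial w$, where $g$ is defined up to sign, and $\|U\|^2=\int|g|^2dA$. The form $g\,d\bar g$ is well defined, and its integrals over small circles about the zeros of $\varphi$ tend to zero. By Stokes' theorem, $\int|\nabla g|^2dA=4\int|\bar\partial U|^2|\varphi|$.

If $\lambda_0(X)>0$, we obtain \eqref{eq:hardy} by applying the spectral gap to $|g|$. Otherwise, consider a zero as in (H), and the annulus about it with radii $1/(3R)$ and $2/(3R)$. The function $g$ changes sign along each circle of this annulus. So Wirtinger's inequality gives $\int|g|^2dA\lesssim\int|\nabla g|^2dA$ on the annulus. The Poincar\'e inequality for $|g|$ extends this estimate to the ball $B(z,R+1)$, for every $z$. Integrating over $z\in X$ proves \eqref{eq:hardy}.

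Now let $\nu\in N(X)$ with $|\mu_\varphi+\nu|\leq\kappa\leq1$. Write $\nu=\bar\partial V$ as in Lemma \ref{lem:vector}, so that $V$ has hyperbolic length $\lesssim1$. We have $(1-\kappa^2+|\nu|^2)|\varphi|\leq-2\re(\nu\varphi)$. Multiplying by $u^2$ and integrating by parts gives
$$
\int_Xu^2(1-\kappa^2+|\nu|^2)|\varphi|\leq4\re\int_XuV\,\bar\partial u\,\varphi\lesssim\|uV\|\,\En_m(u)^{1/2}.
$$
By \eqref{eq:hardy}, $\|uV\|^2\lesssim\int u^2|\nu|^2|\varphi|+\En_m(u)$. After absorbing the first term, we are left with
\begin{equation}\label{eq:final}
\int_Xu^2(1-\kappa^2+|\nu|^2)|\varphi|\lesssim\En_m(u).
\end{equation}

If $\En_m$ is recurrent, this forces $\nu=0$, and $\varphi$ is uniquely extremal by Theorem \ref{thm:BLMM}. In general, the Hahn--Banach theorem provides $\nu$ with $\kappa=1-\gap(\varphi)$. The Poincar\'e inequality on unit balls gives $\int u^2m\,dA\lesssim\int u^2|\varphi|+\En_m(u)$. So \eqref{eq:final} yields $\gap(\varphi)\lesssim\lambda(\varphi)$.
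\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
The surface $Y$ and the unit sphere of $A(Y)$ are compact. Hence, for $\varphi$ on this sphere, $\pi^*\varphi$ is doubling and $m\asymp1$, with constants depending only on $Y$. So $\En_m$ is comparable to the Dirichlet form of $X$, and $\lambda(\pi^*\varphi)\asymp\lambda_0(X)$. If $\varphi$ has a zero of odd order, then $\pi^*\varphi$ satisfies (H) with a constant independent of the covering. Theorem \ref{thm:doubling} now gives (i).

For $\psi\in A(X)$ we have $\int_X\mu_{\pi^*\varphi}\psi=\int_Y\mu_\varphi\,\Theta\psi$. The modulus of this integral is at most $\int_Y|\Theta\psi|$, with equality when $\varphi$ is proportional to $\Theta\psi$. Therefore
$$
1-\|\Theta\|=\inf_{\varphi\in A(Y)\setminus\{0\}}\gap(\pi^*\varphi).
$$
The lower bound in (ii) follows from Theorem \ref{thm:doubling}(i). The upper bound follows from Theorem \ref{thm:doubling}(ii) applied to one fixed $\varphi$ with simple zeros, which exists by Bertini's theorem.
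\end{proof}

\end{document}
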